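\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\AF}{\mathrm{AF}}
\newcommand{\wt}{\mathrm{wt}}

\title{The multinomial dimer model at every multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kenyon and Wolfram proved a large deviation principle for the multinomial dimer model in the iterated limit where first the multiplicity $N$ and then the size of the graph go to infinity. We prove it with no condition on the multiplicity, which may stay fixed or grow at any rate. The result holds on every nondegenerate periodic weighted bipartite graph in every dimension $d\ge2$. It allows exactly prescribed boundary conditions whenever their limit is flexible, and in that case the limit shape is unique. An example shows that neither of these two statements survives without flexibility. The case $N=1$ is the variational principle for the ordinary dimer model, which for $\Z^d$ was known only when $d\le3$.

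The main steps are a patching theorem for general lattices and a proof that the free energy is always differentiable in the magnetic field. We also find the leading finite $N$ correction to the surface tension, and show that the large $N$ limit commutes with the scaling limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{$N$-dimer cover} of a bipartite graph is a multiset $M$ of edges which meets each vertex exactly $N$ times. Given edge weights $w_e>0$, the \emph{multinomial dimer model} \cite{KP} gives $M$ a probability proportional to $\prod_e w_e^{M_e}/M_e!$. For $N=1$ this is the ordinary dimer model. We study random covers of subgraphs $R_n$ of a rescaled periodic graph $\frac1n\Lambda\subset\R^d$ as $n\to\infty$.

On planar graphs a cover is encoded by a height function. Cohn, Kenyon and Propp \cite{CKP} used this to prove a variational principle for dimers on $\Z^2$; see \cite{KOS} for periodic planar graphs. For planar $\Lambda$ and fixed $N$ the height function has a convex gradient potential, so the general theory of random surfaces \cite{Sh,LT} applies.

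Without planarity there is no height function, and covers are compared through their flows. We know of two large deviation principles in this setting. Chandgotia, Sheffield and Wolfram \cite{CSW} treat $\Lambda=\Z^3$ with $N=1$. Kenyon and Wolfram \cite[Theorem 6.1]{KW} treat all dimensions, but send $N\to\infty$ before $n\to\infty$. Their lattices are reflection symmetric and have one vertex of each color per fundamental domain. Their boundary conditions must extend outside the domain, and are imposed only up to a shrinking threshold. They ask what can be said for finite $N$ \cite[Question 10.4]{KW}. For recent work on a different aspect of nonplanar dimers, long-range order, see \cite{KTW}.

This paper proves one theorem for all multiplicities, dimensions and periodic lattices.

\subsection{Large deviations and variational principle}

By a \emph{lattice} we mean a connected $\Z^d$-periodic weighted bipartite graph, $d\geq 2$, which has a periodic fractional perfect matching that is positive on every edge. The last condition holds for every regular graph. Scaling limits of covers of $R_n$ are divergence-free vector fields on a region $R$, with values in the Newton polytope $\mc N$ and some boundary value $b$. Following \cite{KW}, the pair $(R,b)$ is \emph{flexible} if one such field lies in the interior $\mc N^\circ$ almost everywhere. A boundary condition is \emph{hard} if the multiplicities on $\partial R_n$ are prescribed exactly, and \emph{soft} if they are only required to approximate $b$.

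\begin{thm}[Rough statement; see Theorem~\ref{thm:ldp}]\label{thm:intro}
Let $\Lambda$ be any lattice, and let $N_n$ be any positive integers with $N_n\to N\in\{1,2,\dots,\infty\}$. Random $N_n$-dimer covers of $R_n$ satisfy a large deviation principle at speed $N_nn^d$. Up to an additive constant the rate function is
\[
\int_R\sigma_N(\omega(x))\,\dd x,
\]
where the surface tension $\sigma_N$ is the Legendre dual of the free energy $F_N$. This holds with soft boundary conditions for every $(R,b)$, and with hard boundary conditions for every flexible $(R,b)$.
\end{thm}

\begin{cor}[Rough statement; see Corollary~\ref{cor:shape}]
If $(R,b)$ is flexible or $N=\infty$, the rate function has a unique minimizer $\omega_N$, and random covers concentrate on it exponentially fast. Moreover $\|\omega_N-\omega_\infty\|_{L^2}^2=O(N^{-1}\log N)$ as $N\to\infty$.
\end{cor}

For the lattices of \cite{KW}, $\sigma_\infty$ is the surface tension computed there, and the iterated limit corresponds to rapidly growing $N_n$ (Remark~\ref{rem:KW}). So the explicit limit shapes of \cite{KW} appear however slowly $N_n$ diverges, and also when the two limits are taken in the opposite order. Even for $\Z^3$ and $N=1$, the hard boundary statement needs less than \cite{CSW}, where the flow has to stay locally uniformly away from $\partial\mc N$.

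Flexibility cannot be dropped. For the hard boundary statement this was observed in \cite{CSW}. In Section~\ref{sec:example} we give a lattice on which uniqueness fails as well.

\subsection{Free energy and surface tension}

For finite $N$ there is no formula for $\sigma_N$ in general. The following theorem takes its place in the proofs.

\begin{thm}[See Theorem~\ref{thm:C1}]
For every lattice and every $N$, the free energy $F_N$ is continuously differentiable on $\R^d$. In particular $\sigma_N$ is strictly convex on $\mc N^\circ$.
\end{thm}

We also identify the size of the error made by the large $N$ approximation.

\begin{thm}[See Corollary~\ref{cor:sigma}]
If $\Lambda$ has $m$ white vertices per fundamental domain, then for each $s\in\mc N^\circ$,
\[
\sigma_N(s)=\sigma_\infty(s)+\frac{m\log N}{2N}+O(1/N).
\]
\end{thm}

\subsection{Methods}

The framework of flows and the idea of patching by a matching criterion come from \cite{CSW}, and were adapted to large $N$ in \cite{KW}. Our proof has three main ingredients.
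\begin{itemize}
\item We prove a single patching theorem for fractional covers, so that $N$ does not appear in it. As in \cite{CSW}, the obstructions are discrete minimal surfaces. We use only their compactness and the classical density estimate for perimeter minimizers (see \cite{Ma}), neither of which depends on the geometry of the lattice.
\item We rule out a corner of $F_N$ whose subgradients meet $\mc N^\circ$. This follows the chain swapping strategy of \cite{CSW}, a relative of Sheffield's cluster swapping \cite{Sh}.
\item We show that the subgradients at a corner must meet $\mc N^\circ$. In \cite{CSW}, slopes in $\partial\mc N$ are handled through lozenge tilings, which is special to $\Z^3$. We show instead that a corner would make monomers cheap to create, and that cheap monomers force every edge to have positive density.
\end{itemize}

\medskip\noindent\textbf{Outline of paper}: Sections~\ref{sec:background} and~\ref{sec:flows} set up the model and its flows. Section~\ref{sec:free} defines $F_N$ and compares it with $F_\infty$. Section~\ref{sec:patching} proves the patching theorem, and Section~\ref{sec:C1} proves differentiability. Section~\ref{sec:ldp} contains the large deviation principle. Section~\ref{sec:example} gives the example, and Section~\ref{sec:questions} lists what remains open.

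\section{Background and preliminaries}\label{sec:background}

Throughout, $d\ge2$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Lattices and slopes}

We write edges as $e=(u,v)$ with $u$ white and $v$ black. For a function $\phi$ on vertices, $\nabla_e\phi=\phi(v)-\phi(u)$. The \emph{vertex sum} of an edge function $y$ at a vertex $z$ is $\sum_{e\ni z}y_e$.

\begin{definition}
A \emph{lattice} is a connected, locally finite bipartite graph $\Lambda=(W\cup B,E)$ with a free color-preserving action of $\Z^d$ that has finitely many orbits. It comes with invariant weights $w_e>0$ and an equivariant placement of the vertices in $\R^d$, not necessarily injective. Let $\mc P$ be the polytope of invariant functions $p:E\to[0,1]$ with all vertex sums $1$. We require that $\mc P$ contain a strictly positive element $p^0$.
\end{definition}

Let $(W_0\cup B_0,E_0)$ be the quotient graph and $D$ the maximal degree. The existence of $p^0$ implies that $|W_0|=|B_0|=:m$ and that all degrees are at least two. Put $\vec e=v-u\in\R^d$. The \emph{slope} of an invariant edge function $q$ is $s(q)=\sum_{e\in E_0}q_e\vec e$, and the \emph{Newton polytope} is $\mc N=s(\mc P)$.

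A \emph{circulation} is an edge function with zero vertex sums. We view a finite walk $\gamma$ as an edge function, counting $+1$ for each step from white to black and $-1$ for each step from black to white. The sum of all its translates is denoted $\bar\gamma$. Fix a white vertex $u_0$, and walks $\gamma_1,\dots,\gamma_d$ from $u_0$ to its translates by the standard basis vectors.

\begin{lemma}\label{lem:cycles}
There are finitely many closed walks $\beta_k$ in $\Lambda$ and linear functionals $t_k$ such that every invariant circulation satisfies $q=\sum_is_i(q)\bar\gamma_i+\sum_kt_k(q)\bar\beta_k$. The interior $\mc N^\circ$ is the set of slopes of strictly positive elements of $\mc P$.
\end{lemma}

\begin{proof}
Invariant circulations are spanned by closed walks in the quotient based at the image of $u_0$. Such a walk lifts to a walk from $u_0$ to a translate of $u_0$, which can be closed up using translates of the $\gamma_i$. The slope of $\bar\gamma$ is the displacement of $\gamma$, and this identifies the coefficient of $\bar\gamma_i$. It follows that $s$ maps the affine hull of $\mc P$ onto $\R^d$. Hence it maps the relative interior of $\mc P$ onto $\mc N^\circ$.
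\end{proof}

Vertices at bounded Euclidean distance are joined by paths of bounded length. So $\Lambda$ inherits the isoperimetric inequality of $\Z^d$: at least $c|S|^{1-1/d}$ edges leave any finite vertex set $S$.

\subsection{Definition of the model}

Let $G\subset\Lambda$ be a finite subgraph. A vertex of $G$ is \emph{interior} if all its edges in $\Lambda$ belong to $G$, and the other vertices form $\partial G$. A \emph{fractional cover} of $G$ is a function $y:E(G)\to[0,1]$ whose vertex sums are $1$ at interior vertices and at most $1$ on $\partial G$. An \emph{$N$-dimer cover} of $G$ is an integer function $M$ such that $M/N$ is a fractional cover. Its vertex sums $N_z$ are its \emph{multiplicities}. Note that boundary multiplicities are free unless we say otherwise. The weight of $M$ is
\begin{equation}\label{eq:wt}
\wt(M)=\prod_{u\in W\cap G}\Big(N_u!\prod_{e\ni u}\frac{w_e^{M_e}}{M_e!}\Big),
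\end{equation}
and the weight of a set of covers is the sum of their weights.

The \emph{blow-up} $\Lambda^{(N)}$ replaces each vertex by $N$ copies at the same position, and each edge by a complete bipartite graph with the same weight. It is again a lattice. With all multiplicities fixed, \eqref{eq:wt} is the total weight of the lifts of $M$ to a blow-up of $G$, divided by $\prod_{v\in B\cap G}N_v!$. So it defines the multinomial measure of \cite{KP,KW}.

At each white vertex there are at most $C^N$ choices for $M$, and the factor in \eqref{eq:wt} lies in $[C^{-N},C^N]$, with $C$ independent of $N$. We use this repeatedly in the following form:
\begin{equation}\label{eq:cost}
\text{forgetting or altering covers at $k$ given white vertices costs a factor of at most $C^{Nk}$.}
\end{equation}

\subsection{Flows in finite graphs}

We need two classical facts about a finite bipartite graph; see \cite{Sc}.

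\emph{Hoffman's circulation theorem.} Let $\tau$ be an edge function and let $I_e$ be compact intervals. There is a $y\in\prod_eI_e$ with the same vertex sums as $\tau$ if and only if
\begin{equation}\label{eq:hoffman}
\sum_e\max_{t\in I_e}\,(t-\tau_e)\nabla_e\one_U\ge0\qquad\text{for every vertex set }U.
\end{equation}

\emph{Rounding.} The values of any edge function can be rounded up or down to integers in such a way that each vertex sum is also rounded up or down. In particular, values and sums which are already integers do not change.

\subsection{Equilibrium states}\label{sec:eq}

Let $G_L$ be the subgraph of $\Lambda$ induced on $[0,L)^d$, and let $Z_{L,N}(\alpha)$ be the weight of all its $N$-dimer covers when $w_e$ is replaced by $w_e\ee^{\alpha\cdot\vec e}$.

The perfect matchings of $\Lambda$ form a subshift of finite type. An invariant probability measure $\mu$ on it has edge probabilities $p\in\mc P$, slope $s(\mu)=s(p)$, and entropy $h(\mu)$ per fundamental domain. The functional $\Pi(\mu)=h(\mu)+\sum_{e\in E_0}p_e\log w_e$ is affine and upper semicontinuous. Its maximizers are the \emph{equilibrium states}. We use the following standard results \cite[Chapters 3 and 4]{Ru}, the second of which is the Shannon--McMillan theorem combined with the ergodic theorem.
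\begin{enumerate}
\item[(E1)] (Variational principle.) $\lim_L L^{-d}\log Z_{L,1}(\alpha)=\max_\mu\big(\Pi(\mu)+\alpha\cdot s(\mu)\big)$. Almost every ergodic component of an equilibrium state is an equilibrium state.
\item[(E2)] If $\mu$ is ergodic, there are sets of $1$-dimer covers of $G_L$ of weight at least $\exp(L^d(\Pi(\mu)-o(1)))$ on which $L^{-d}\sum_eM_e\vec e\to s(\mu)$ uniformly.
\item[(E3)] (Lanford--Ruelle.) Equilibrium states are Gibbs measures. In particular, if an event has probability one, then almost surely it contains every configuration that differs from the sample on finitely many edges.
\end{enumerate}
The same results apply to pairs of perfect matchings. Since entropy is subadditive, a product of equilibrium states is an equilibrium state for pairs, and the marginals of an equilibrium state for pairs are equilibrium states.

\section{Covers and vector fields}\label{sec:flows}

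\subsection{Weak topology and boundary values}

Let $R$ be the closure of a bounded Lipschitz domain. A \emph{lattice approximation} of $R$ is a sequence of finite subgraphs $R_n\subset\frac1n\Lambda$ with two properties. Every neighborhood of $R$ eventually contains $R_n$, and for each compact $K\subset R^\circ$, all vertices in $K$ are eventually interior vertices of $R_n$.

The \emph{flow} of a fractional cover $y$ of $R_n$ is the vector-valued measure $[y]$ which spreads the mass $n^{-d}y_e\vec e$ uniformly along each edge $e$, drawn as a segment. Here $\vec e$ is the unscaled edge vector. For an $N$-dimer cover we write $\omega_M=[M/N]$. We work in the space of vector-valued measures on a fixed large ball with a fixed bound on the total variation. In the weak topology this space is compact and metrizable, and we fix a metric on it.

An \emph{asymptotic flow} is a measurable $\omega:R\to\mc N$ which is divergence-free in $R^\circ$ as a distribution. These form a compact convex set $\AF(R)$. The \emph{boundary value} of a flow is the distribution
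\[
T\omega(\varphi)=\int\nabla\varphi\cdot\dd\omega,\qquad\varphi\in C^\infty(\R^d).
\]
The map $T$ is continuous for the norm $\|b\|=\sup\{b(\varphi):\|\varphi\|_{C^2}\le1\}$. For $\omega\in\AF(R)$, $T\omega$ is the flux through $\partial R$. For a fractional cover, $T[y](\varphi)=n^{1-d}\sum_ey_e\nabla_e\varphi$ depends only on the vertex sums. We set $\AF(R,b)=\{\omega\in\AF(R):T\omega=b\}$, and always assume it is nonempty.

\begin{definition}[See {\cite[Lemma 7.2]{KW}}]
The pair $(R,b)$ is \emph{flexible} if some $\omega^*\in\AF(R,b)$ takes values in $\mc N^\circ$ almost everywhere.
\end{definition}

\subsection{Convergence and approximation}

\begin{lemma}\label{lem:limits}
If $y_n$ are fractional covers of $R_n$, every limit point of $[y_n]$ lies in $\AF(R)$.
\end{lemma}

\begin{proof}
Along a subsequence, the values of $y_n$ on each edge orbit $e\in E_0$ converge weakly to a function $p_e:R\to[0,1]$. The vertex constraints pass to the limit, so $p(x)\in\mc P$ almost everywhere and the limit flow $s(p(x))$ lies in $\mc N$. For $\varphi$ compactly supported in $R^\circ$ and large $n$, we have $T[y_n](\varphi)=T[p^0](\varphi)$. This tends to $\int s(p^0)\cdot\nabla\varphi=0$.
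\end{proof}

\begin{lemma}\label{lem:approx}
For every $\omega\in\AF(R)$ there are fractional covers $\zeta_n$ of $R_n$ with $[\zeta_n]\to\omega$.
\end{lemma}

\begin{proof}
By a diagonal argument, we may first change $\omega$ by an arbitrarily small amount in $L^1$.

Since $\partial R$ is Lipschitz, there is a smooth inward pointing vector field $X$ such that $\Theta_t=\mathrm{id}+tX$ maps $R$ into $R^\circ$ for small $t>0$. The pullback $\det(D\Theta_t)(D\Theta_t)^{-1}\omega\circ\Theta_t$ is divergence-free on a neighborhood of $R$. It takes values within $O(t)$ of $\mc N$, and tends to $\omega$ in $L^1(R)$. Mixing in a proportion $O(t)$ of the constant $s(p^0)\in\mc N^\circ$ brings its values back into $\mc N$. So we may assume that $\omega$ is an asymptotic flow on a neighborhood of $R$.

Choose a measurable $p(x)\in\mc P$ of slope $\omega(x)$, mollify it, and mix in a little of $p^0$. We may thus assume that $\omega=s(p)$, with $p$ smooth and bounded away from zero near $R$. Put $q(x)=p(x)-p^0$. For $j\in\Z^d$, let $a_i(j)$ be the mean of $s_i(q)$ over the face of the cube $\frac1n(j+[-\frac12,\frac12]^d)$ in the positive $i$th direction. Near $R$, define
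\[
\zeta_n=p^0+\sum_j\Big(\sum_ia_i(j)\,(\gamma_i+j)+\sum_kt_k(q(j/n))\,(\beta_k+j)\Big),
\]
where $\gamma+j$ denotes the translate of $\gamma$ by $j$. The sum over $j$ is a circulation, by the divergence theorem for $s(q)$ on each small cube. By Lemma~\ref{lem:cycles}, $\zeta_n(e)=p_e(u)+O(1/n)$ for $e=(u,v)$. So for large $n$, $\zeta_n$ is positive and restricts to a fractional cover of $R_n$. Its flow tends to $\omega$.
\end{proof}

A \emph{cutoff} is a smooth compactly supported function with values in $[0,1]$. Fix cutoffs $\eta_k$ on $R^\circ$ which equal $1$ at distance at least $1/k$ from $\partial R$ and satisfy $|\nabla\eta_k|\le Ck$.

\begin{lemma}\label{lem:trace}
If $\omega,\omega_0\in\AF(R,b)$ and $f\in BV(R^\circ)$, then $\int f\,(\omega_0-\omega)\cdot\nabla\eta_k\to0$.
\end{lemma}

\begin{proof}
For $\varphi\in C^\infty(\R^d)$, we have
\[
\int\varphi\,(\omega_0-\omega)\cdot\nabla\eta_k=-\int\eta_k\,(\omega_0-\omega)\cdot\nabla\varphi\longrightarrow T\omega(\varphi)-T\omega_0(\varphi)=0.
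\]
The trace theorem for $BV$ functions \cite[Section 5.3]{EG} gives $\limsup_k\int|f-\varphi||\nabla\eta_k|\le C\int_{\partial R}|f-\varphi|$. The right side can be made arbitrarily small by the choice of $\varphi$.
\end{proof}

\section{Free energy and surface tension}\label{sec:free}

For finite $N$, the \emph{free energy} is
\[
F_N(\alpha)=\lim_{L\to\infty}\frac1{NL^d}\log Z_{L,N}(\alpha).
\]
The limit exists by (E1) applied to the blow-up, because counting lifts gives
\begin{equation}\label{eq:blowup}
F_1^{\Lambda^{(N)}}=NF_N+m\log N!.
\end{equation}
The \emph{surface tension} is $\sigma_N(s)=\sup_\alpha(\alpha\cdot s-F_N(\alpha))$. By (E1) and convex duality,
\begin{equation}\label{eq:sigma1}
-\sigma_1(s)=\max\{\Pi(\mu):s(\mu)=s\}.
\end{equation}
For $N=\infty$ we define
\[
\sigma_\infty(s)=\min_{p\in\mc P,\ s(p)=s}\ \sum_{e\in E_0}p_e\log\frac{p_e}{w_e},\qquad F_\infty(\alpha)=\max_{s\in\mc N}\big(\alpha\cdot s-\sigma_\infty(s)\big).
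\]
When $m=1$, $\mc P$ is a simplex and $F_\infty(\alpha)=\log\sum_{e\in E_0}w_e\ee^{\alpha\cdot\vec e}$, which is the formula of \cite{KW}. Since $t\log t$ is strongly convex on $[0,1]$, $\sigma_\infty$ is strongly convex on $\mc N$. Hence $F_\infty$ is $C^1$. Put
\[
\kappa_N=\frac mN\log\frac{N!\,\ee^N}{N^N}\le\frac mN\Big(1+\frac12\log N\Big).
\]

\begin{thm}\label{thm:compare}
For each $\alpha$ there is a constant $C$ such that for all finite $N$ and $L$,
\[
-\kappa_N-\frac CL\le\frac{\log Z_{L,N}(\alpha)}{NL^d}-F_\infty(\alpha)\le\min\Big\{0,\ \frac CN-\frac{m\log N}{2N}\Big\}+\frac CL.
\]
\end{thm}

\begin{proof}
Absorb $\alpha$ into the weights, and let $p\in\mc P$ maximize $\sum_{E_0}p_e\log(w_e/p_e)$. It is strictly positive, since otherwise moving toward $p^0$ would increase the sum. By Lagrange multipliers, $w_e=p_e\ee^{g(u)+g(v)}$ for an invariant function $g$, and then $F_\infty=\sum_{z\in W_0\cup B_0}g(z)$. Therefore
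\[
Z_{L,N}=\exp\big(NL^dF_\infty+O(NL^{d-1})\big)Z^p,
\]
where $Z^p$ is the partition function of $G_L$ with edge weights $p$.

For the lower bound, by \eqref{eq:cost} we may replace $Z^p$ by the corresponding sum $Z^p_{\rm tor}$ on the torus $\Lambda/L\Z^d$, which has $K=mL^d$ white vertices. The weights $p_e/N$ on the blow-up of the torus form a doubly stochastic matrix of order $NK$, with permanent $N!^KN^{-NK}Z^p_{\rm tor}$. A doubly stochastic matrix of order $r$ has permanent at least $r!/r^r\ge\ee^{-r}$ \cite{Eg,Fa}. So $Z^p_{\rm tor}\ge\exp(-NL^d\kappa_N)$.

For the upper bound, let each interior white vertex of $G_L$ send $N$ independent balls along its edges, with probabilities $p_e$. Let $B'$ be the set of black vertices all of whose neighbors are interior. By \eqref{eq:cost}, $Z^p\le C^{NL^{d-1}}P$, where $P\le 1$ is the probability that every vertex of $B'$ receives exactly $N$ balls. For $v\in B'$, let $v^+$ be the vertex two steps along a shortest path from $v$ to $B\setminus B'$. Let $a=\min_ep_e$, and set $\phi_v=0$ outside $B'$. Fourier inversion gives
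\[
P\le\int\prod_u\Big|\sum_{e=(u,v)}p_e\ee^{i\phi_v}\Big|^N\prod_{v\in B'}\frac{\dd\phi_v}{2\pi}
\le\int\prod_{v\in B'}\ee^{-Na^2(1-\cos(\phi_v-\phi_{v^+}))}\frac{\dd\phi_v}{2\pi}.
\]
Here we used $|\sum_jp_j\ee^{i\phi_j}|^2=1-2\sum_{j<k}p_jp_k(1-\cos(\phi_j-\phi_k))$. Integrating in order of decreasing distance to $B\setminus B'$ gives $P\le(C/\sqrt N)^{|B'|}$. Finally, $|B'|=mL^d-O(L^{d-1})$.
\end{proof}

\begin{cor}\label{cor:sigma}
We have $\sigma_\infty\le\sigma_N\le\sigma_\infty+\kappa_N$. Each $\sigma_N$ is convex and continuous on $\mc N$ and infinite elsewhere. For $s\in\mc N^\circ$, $\sigma_N(s)=\sigma_\infty(s)+\frac{m\log N}{2N}+O(1/N)$.
\end{cor}

\begin{proof}
The inequalities are dual to $F_\infty-\kappa_N\le F_N\le F_\infty$. A finite lower semicontinuous convex function on a polytope is continuous \cite[Theorem 10.2]{Ro}. For the last statement, take a subgradient $\alpha$ of $\sigma_\infty$ at $s$, and apply Theorem~\ref{thm:compare} in $\sigma_N(s)\ge\alpha\cdot s-F_N(\alpha)$.
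\end{proof}

All cubes in this paper are closed and axis-parallel. For a cube $Q$, a \emph{cover of $Q$} means a cover of the subgraph of $\frac1n\Lambda$ induced on $Q$.

\begin{cor}\label{cor:cube}
Let $N_n\to N\in\{1,\dots,\infty\}$. With edge weights $w_e\ee^{\alpha\cdot\vec e}$, the $N_n$-dimer covers of a cube $Q$ have total weight $\exp\big(N_nn^d(|Q|F_N(\alpha)+o(1))\big)$.
\end{cor}

\begin{proof}
The graph lies between translates of $G_L$ and $G_{L+O(1)}$, where $L^d\sim|Q|n^d$. Restrict covers from the larger graphs to the smaller ones and use \eqref{eq:cost}. Then apply the definition of $F_N$ if $N<\infty$, and Theorem~\ref{thm:compare} if $N=\infty$.
\end{proof}

\section{Patching configurations for every $N$}\label{sec:patching}

\subsection{Statement and set up}

The next theorem inserts prescribed covers into many cubes at once without changing any vertex sum. For a cube $Q$ and a fixed $\delta$, let $Q(t)$ be the concentric cube scaled by $1-t\delta$. We write $Q'=Q(1)$.

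\begin{thm}\label{thm:patching}
For $s\in\mc N^\circ$ and $\delta\in(0,\frac12)$ there is a number $\varepsilon(s,\delta)>0$, depending otherwise only on $\Lambda$, with the following property. Let $\omega\in\AF(R)$. Let $Q_1,\dots,Q_J\subset R^\circ$ be disjoint cubes, and let $s_j\in\mc N^\circ$ satisfy
\begin{equation}\label{eq:good}
\frac1{|Q_j|}\int_{Q_j}|\omega-s_j|\le\varepsilon(s_j,\delta).
\end{equation}
Let $\tau_n$ be fractional covers of $R_n$ with $T[\tau_n]\to T\omega$, and let $\xi_n^j$ be fractional covers of $Q_j$ with $[\xi_n^j]\to s_j\one_{Q_j}$.

Then for all large $n$ there is a fractional cover of $R_n$ which has the same vertex sums as $\tau_n$ and which, for each $j$, equals $\xi_n^j$ on every edge with white end in $Q_j'$.
\end{thm}

The flows $[\tau_n]$ need not be close to $\omega$, and both $\tau_n$ and $\xi^j_n$ may take only the values $0$ and $1$.

\subsection{Proof of the patching theorem}

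Suppose the conclusion fails along a subsequence. We pass to further subsequences without comment. By Lemma~\ref{lem:limits}, $[\tau_n]\to\omega_0\in\AF(R)$ with $T\omega_0=T\omega$.

Call an edge \emph{fixed} if its white end lies in some $Q_j'$, and \emph{free} otherwise. Write $\xi$ for the function equal to $\xi_n^j$ on $Q_j$. Let $I_e=\{\xi_e\}$ on fixed edges and $I_e=[0,1]$ on free edges. For $y$ with values in $[0,1]$, put
\[
g_e(y,U)=\max_{t\in I_e}\,(t-y_e)\nabla_e\one_U.
\]
Let $U_n$ minimize $\sum_eg_e(\tau_n,U)$ over vertex sets of $R_n$. By \eqref{eq:hoffman}, the minimum is negative. In the notation
\[
\Phi_n(y,\chi)=n^{1-d}\sum_{e=(u,v)}\chi(u)\,g_e(y,U_n),
\]
this says that $\Phi_n(\tau_n,1)<0$.

On free edges $g_e\ge0$, and on fixed edges $g_e(\xi,U)=0$. Call $e$ \emph{cut} if exactly one of its ends is in $U$; for other edges $g_e=0$. If $p\in\mc P$ has minimum value $a$, then also $p_e\le1-a$, so
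\begin{equation}\label{eq:elliptic}
a\le g_e(p,U)\le1\qquad\text{on free cut edges.}
\end{equation}
On every edge, $g_e(y,U)-g_e(y',U)=(y_e'-y_e)\nabla_e\one_U$. If $y$ and $y'$ have the same vertex sums on the support of a cutoff $\chi$, summation by parts therefore gives
\begin{equation}\label{eq:parts}
\Phi_n(y,\chi)-\Phi_n(y',\chi)=n^{1-d}\sum_{e=(u,v)}(y_e-y_e')\,\one_{U_n}(v)\,\nabla_e\chi.
\end{equation}

\emph{Step 1: compactness.} The fixed edges contribute $O(1)$ to $\Phi_n(\tau_n,1)$. Indeed, the restriction of $\xi-\tau_n$ to them has nonzero vertex sums at only $O(n^{d-1})$ vertices. Since the total is negative, the free edges contribute $O(1)$ as well. Let $\Omega=R^\circ\setminus\bigcup_jQ_j'$. For every cutoff $\psi$ supported in $\Omega$, \eqref{eq:parts} gives
\[
\limsup_n\Phi_n(p^0,\psi)\le C+C\int|\nabla\psi|,
\]
with $C$ independent of $\psi$. We can exhaust $\Omega$ by cutoffs with $\int|\nabla\psi|$ bounded. By \eqref{eq:elliptic}, each compact subset of $\Omega$ eventually contains at most $Cn^{d-1}$ cut edges, with $C$ independent of the subset.

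View the restriction of $\one_{U_n}$ to a vertex orbit as a function which is constant on the cells of $\frac1n\Z^d$. By $BV$ compactness it converges in $L^1_{\rm loc}(\Omega)$ to some $f\in BV(\Omega;\{0,1\})$. The limit is the same for all orbits, since $\Lambda$ is connected and only $o(n^d)$ edges are cut. Extend $f$ by zero to an element of $BV(R^\circ)$. If $\nabla\chi$ is supported in $\Omega$, and if $[y_n]\to\omega_1$ and $[y_n']\to\omega_2$ near the support of $\chi$, then \eqref{eq:parts} yields
\begin{equation}\label{eq:partslimit}
\Phi_n(y_n,\chi)-\Phi_n(y_n',\chi)\longrightarrow\int f\,(\omega_1-\omega_2)\cdot\nabla\chi.
\end{equation}

\emph{Step 2: density estimate.} Changing $U_n$ in a compact subset of $\Omega$ changes $\sum_eg_e(\tau_n,U)$ and $\sum_eg_e(p^0,U)$ by the same amount, because $\tau_n-p^0$ has zero vertex sums there. So such changes cannot decrease the second sum.

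Let $z\in U_n$, and let $S_\rho$ be the part of $U_n$ within graph distance $\rho$ of $z$. Consider those $\rho$ for which the ball of radius $\rho+1$ stays in the compact subset. Suppose $A_1$ edges join $S_\rho$ to the complement of $U_n$, and $A_2$ edges join it to $U_n\setminus S_\rho$. Comparing $U_n$ with $U_n\setminus S_\rho$ and using \eqref{eq:elliptic}, we get $A_1\le CA_2$. By the isoperimetric inequality,
\[
c|S_\rho|^{1-1/d}\le A_1+A_2\le CA_2\le C\big(|S_{\rho+1}|-|S_\rho|\big).
\]
As $|S_0|=1$, induction gives $|S_\rho|\ge c\rho^d$, with $c$ depending only on $\Lambda$. The same argument applies to the complement of $U_n$.

\emph{Step 3: the contribution of one cube.} By Lemma~\ref{lem:approx}, choose fractional covers $\zeta_n$ with $[\zeta_n]\to\omega$. Say that $Q_j$ is \emph{crossed} if some cut edge has an end in the shell $Q_j(\frac25)\setminus Q_j(\frac35)$. We may assume that this does not depend on $n$.

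Suppose $Q_j$ is not crossed. Shells are connected because $d\ge2$, so $\one_{U_n}$ is constant on a slightly thinner shell. Take a cutoff $\chi_j$ which is $1$ on $Q_j'$ and whose gradient is supported in the interior of that thinner shell. The right side of \eqref{eq:parts} is then a multiple of $\sum_e(y_e-y'_e)\nabla_e\chi_j=0$. Hence, for large $n$ and with no error term,
\begin{equation}\label{eq:uncrossed}
\Phi_n(\tau_n,\chi_j)=\Phi_n(\zeta_n,\chi_j)=\Phi_n(\xi,\chi_j)\ge0.
\end{equation}

Suppose $Q_j$ is crossed, and let $\ell$ be its side length. We may assume that cut edges in the shell converge to a point. The ball of radius $\delta\ell/20$ about this point lies in $Q_j(\frac15)\setminus Q_j(\frac45)$. By Step 2, $f$ takes each of the values $0$ and $1$ on a volume at least $c(\delta\ell)^d$ of the ball. By the relative isoperimetric inequality and lower semicontinuity of the perimeter, the ball contains at least $c(\delta\ell n)^{d-1}$ cut edges for large $n$. These constants depend only on $\Lambda$.

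Choose a strictly positive $p^j\in\mc P$ of slope $s_j$, depending only on $s_j$, and let $a_j$ be its minimum value. Take a cutoff $\chi_j$ supported in $Q_j^\circ$, equal to $1$ on $Q_j(\frac15)$, with $|\nabla\chi_j|\le C/(\delta\ell)$. Take a second cutoff $\chi_j'$ supported in $Q_j(\frac45)$ and equal to $1$ near $Q_j'$. By \eqref{eq:elliptic},
\[
\Phi_n(p^j,\chi_j-\chi_j')\ge ca_j(\delta\ell)^{d-1}.
\]
The flows of $p^j$ and $\xi$ both tend to $s_j$ on $Q_j$, so \eqref{eq:partslimit} gives $\Phi_n(p^j,\chi_j')=\Phi_n(\xi,\chi_j')+o(1)\ge o(1)$. Add these two bounds, and use \eqref{eq:partslimit} and \eqref{eq:good} to replace $p^j$ by $\zeta_n$:
\begin{equation}\label{eq:crossed}
\liminf_n\Phi_n(\zeta_n,\chi_j)\ge ca_j(\delta\ell)^{d-1}-C\varepsilon(s_j,\delta)\,\delta^{-1}\ell^{d-1}.
\end{equation}
We define $\varepsilon(s_j,\delta)$ to be a small enough multiple of $a_j\delta^d$ that the right side is positive.

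\emph{Step 4: conclusion.} If no cube is crossed, then \eqref{eq:uncrossed} gives $\Phi_n(\tau_n,1)\ge\sum_j\Phi_n(\tau_n,\chi_j)\ge0$, a contradiction.

Otherwise \eqref{eq:uncrossed} and \eqref{eq:crossed} give $c_0:=\liminf_n\sum_j\Phi_n(\zeta_n,\chi_j)>0$. Take $k$ so large that $\eta_k=1$ on all the cubes. Then $\Phi_n(\zeta_n,\eta_k)\ge\sum_j\Phi_n(\zeta_n,\chi_j)$, and $\Phi_n(\tau_n,\eta_k)\le\Phi_n(\tau_n,1)<0$. By \eqref{eq:partslimit},
\[
\int f\,(\omega_0-\omega)\cdot\nabla\eta_k\le-c_0
\]
for all large $k$. This contradicts Lemma~\ref{lem:trace}.\qed

\section{Differentiability of the free energy}\label{sec:C1}

\begin{thm}\label{thm:C1}
For every lattice and every $N\in\{1,\dots,\infty\}$, $F_N$ is $C^1$ on $\R^d$. Consequently, if $\sigma_N$ is affine on a nontrivial segment, it has no subgradient at the midpoint. In particular $\sigma_N$ is strictly convex on $\mc N^\circ$.
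\end{thm}

The consequence holds because a subgradient $\alpha$ at the midpoint would put the whole segment in $\partial F_N(\alpha)$. We have already treated $N=\infty$. By \eqref{eq:blowup} we may take $N=1$, and by changing the weights it suffices to consider $\alpha=0$. Write $F=F_1$ and $\Sigma=\partial F(0)$. By \eqref{eq:sigma1}, $\Sigma$ is the set of slopes of equilibrium states. Since a differentiable convex function is $C^1$, we must show that $\Sigma$ is a single point.

\subsection{Monomers and boundary slopes}

\begin{prop}\label{prop:interior}
If $\Sigma$ has more than one point, then it meets $\mc N^\circ$.
\end{prop}

For the proof we allow uncovered vertices, or monomers, with activity $\lambda>0$. For a set $S$ of vertices in a finite bipartite graph, let $Z(S)$ be the sum of $\lambda^{\#\text{monomers}}\prod_{e\in M}w_e$ over all matchings $M$ of the graph with $S$ deleted. Put $Z=Z(\emptyset)$ and $r_z=Z(z)/Z$. Then $\partial_\lambda\log Z=\sum_zr_z$, and the edge $e=(u,v)$ has probability $p_e=w_eZ(u,v)/Z$.

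The next lemma consists of standard path switching inequalities; compare \cite{HL,JSV,BSVV}.

\begin{lemma}\label{lem:switch}
For edges $e=(u,v)$ and $e'=(u',v)$ with $u\ne u'$,
\[
p_e\ge w_er_ur_v\qquad\text{and}\qquad r_{u'}\ge\frac{w_e}{2w_{e'}}\,p_{e'}\,r_u.
\]
The same holds with the colors exchanged.
\end{lemma}

\begin{proof}
Let $M$ be a matching that avoids $u$, and $M'$ one that avoids $v$. The component of $v$ in $M\triangle M'$ is a path starting at $v$, possibly trivial. It enters white vertices along edges of $M$, so it does not contain $u$. Exchange $M$ and $M'$ along this path. This operation is injective and preserves the multiset of edges. It gives $Z(u)Z(v)\le Z(u,v)Z$, which is the first inequality.

If $M'$ also avoids $u'$, the path either misses $u'$ or ends there. The same operation gives
\[
Z(u)Z(u',v)\le Z(u,v)Z(u')+Z(u,u',v)Z.
\]
Multiply by $w_e$, and use $w_eZ(u,v)\le Z$ and $w_eZ(u,u',v)\le Z(u')$.
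\end{proof}

Let $P_L(\lambda,\alpha)=L^{-d}\log Z$ for the torus $\Lambda/L\Z^d$ with weights $w_e\ee^{\alpha\cdot\vec e}$. It is increasing in $\lambda$ and convex in $(\log\lambda,\alpha)$. Let $Y_L(\lambda,\alpha)$ be the analogous sum over matchings of $G_L$, in which only interior monomers receive the factor $\lambda$. Thus $Y_L(0,\alpha)=Z_{L,1}(\alpha)$.

Let $\lambda\le1$. A matching of $G_L$ is a matching of the torus, so $P_L\ge L^{-d}\log Y_L-O(1/L)$ for fixed $\lambda$. Cutting the torus into copies of $G_K$ gives $\limsup_LP_L\le K^{-d}\log Y_K+C/K$, with $C$ independent of $\lambda$. Letting $\lambda\to0$ and then $K\to\infty$, we obtain
\begin{equation}\label{eq:lambda0}
\liminf_LP_L(\lambda,\alpha)\ge F(\alpha),\qquad\lim_{\lambda\to0}\limsup_LP_L(\lambda,\alpha)=F(\alpha).
\end{equation}

\begin{lemma}\label{lem:cheap}
If $\Sigma$ has more than one point, there is a $c_1>0$ such that $\liminf_LP_L(\lambda,0)\ge F(0)+c_1\lambda$ for all $\lambda\in(0,1]$.
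\end{lemma}

\begin{proof}
There are two ergodic equilibrium states with different slopes. Let $\Xi_1,\Xi_2$ be the sets of covers of $G_L$ which (E2) attaches to them. Sample $(M_1,M_2)\in\Xi_1\times\Xi_2$ with probability proportional to its weight. The set $M_1\triangle M_2$ consists of cycles and of $O(L^{d-1})$ paths with ends in $\partial G_L$. The vector $\sum_e(M_1-M_2)_e\vec e$ has length at least $cL^d$, and cycles contribute nothing to it. So for large $L$, the set $X$ of edges of $M_2$ that lie on paths always has $|X|\ge cL^d$.

For a set $A$ of disjoint edges, let $\mc M(A)$ be the set of matchings $M$ of $G_L$ with the following property: one can choose an end of each edge of $A$ so that the interior monomers of $M$ are exactly the chosen interior vertices.

Suppose $A\subset X$. Delete $A$ from $M_2$. This breaks each path into segments, possibly single vertices. Exchange $M_1$ and $M_2$ on every second segment, counting from the end of the path that comes first in a fixed order. Each edge of $A$ now has one end uncovered in the first matching and its other end uncovered in the second. No other interior monomers are created, so both matchings lie in $\mc M(A)$. For fixed $A$ this map is injective, since the image and $A$ determine $M_1+M_2$, and hence the exchanged segments. With $\bar w=\max_ew_e$, it follows that
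\[
\mathbb P(A\subset X)\,\wt(\Xi_1)\wt(\Xi_2)\le\bar w^{|A|}\,\wt(\mc M(A))^2.
\]
Take square roots and use $\sqrt t\ge t$ on $[0,1]$. Uniformly in $A$,
\begin{equation}\label{eq:sqrt}
\wt(\mc M(A))\ge\bar w^{-|A|/2}\,\mathbb P(A\subset X)\,\ee^{L^d(F(0)-o(1))}.
\end{equation}

A matching with $k$ interior monomers lies in $\mc M(A)$ for at most $D^k(1+D)^{|\partial G_L|}$ sets $A$, each of size at least $k$. Therefore, by \eqref{eq:sqrt},
\[
(1+D)^{|\partial G_L|}\,Y_L(\lambda,0)\ge\sum_A\Big(\frac\lambda D\Big)^{|A|}\wt(\mc M(A))\ge\ee^{L^d(F(0)-o(1))}\ \mathbb E\Big[\Big(1+\frac\lambda{D\sqrt{\bar w}}\Big)^{|X|}\Big].
\]
Since $|X|\ge cL^d$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interior}]
By \eqref{eq:lambda0}, for each $k$ there is a $\lambda_k'\in(0,1/k)$ such that $\limsup_LP_L(\lambda_k',0)\le F(0)+c_1/(3k)$. By Lemma~\ref{lem:cheap} and the mean value theorem, for any large enough $L_k$ there is a $\lambda_k\in[\lambda_k',1/k]$ with
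\begin{equation}\label{eq:rsum}
\sum_{z\in W_0\cup B_0}r_z=\partial_\lambda P_{L_k}(\lambda_k,0)\ge c_1/2.
\end{equation}
Here we used that $r_z$ is invariant on the torus. By \eqref{eq:lambda0} and monotonicity in $\lambda$, we may let $L_k$ grow so fast that $P_{L_k}(\lambda_k,\alpha)$ and $P_{L_k}(2\lambda_k,\alpha)$ both tend to $F(\alpha)$ for all $\alpha$.

Along a subsequence, the edge probabilities $p_e$ and the ratios $r_z$ at $(\lambda_k,0)$ converge, the latter in $[0,\infty]$. We use the same letters for the limits. By convexity in $\log\lambda$, the monomer density tends to zero, so $p\in\mc P$. By convexity in $\alpha$, the slope $s(p)=\lim_k\nabla_\alpha P_{L_k}(\lambda_k,0)$ lies in $\Sigma$.

Let $A=\{u\in W_0:r_u>0\}$, and let $A'\subset B_0$ be its set of neighbors. A matching of the torus has equally many white and black monomers, so $A$ is nonempty by \eqref{eq:rsum}. By the second inequality of Lemma~\ref{lem:switch}, every edge at $A'$ with $p_e>0$ has its white end in $A$. Summing $p$ over these edges gives $|A'|\le|A|$. On the other hand, $p^0$ sends mass $|A|$ from $A$ to $A'$, which can receive only $|A'|$ in total. As $p^0$ is strictly positive, $A'$ has no neighbors outside $A$. By connectedness $A=W_0$.

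In the same way $r_v>0$ for all black $v$. The first inequality of Lemma~\ref{lem:switch} now shows that $p$ is strictly positive. So $s(p)\in\mc N^\circ$ by Lemma~\ref{lem:cycles}.
\end{proof}

\subsection{Chain swapping and interior slopes}

The two lemmas of this subsection extend the argument given for $\Z^3$ in \cite{CSW}.

A pair $(M_1,M_2)$ of perfect matchings of $\Lambda$ defines a bijection $\pi$ of $W$: follow the edge of $M_1$, then the edge of $M_2$. Let the pair have an invariant law $\nu$, and mark a white vertex according to counting measure on a fundamental domain. Since $\pi$ is an equivariant bijection, moving the mark by $\pi$ and translating it back preserves this measure. By Birkhoff's theorem, almost surely
\begin{equation}\label{eq:velocity}
V(u):=\lim_{k\to+\infty}\frac{\pi^ku-u}k=\lim_{k\to-\infty}\frac{\pi^ku-u}k\quad\text{exists for every }u\in W.
\end{equation}
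The \emph{velocity} $V$ is constant on each component of $M_1\cup M_2$, and vanishes on finite components. It is the conditional expectation of $\pi u-u$ given the invariant $\sigma$-field. So if $\nu_1,\nu_2$ are the marginals,
\begin{equation}\label{eq:meanV}
\sum_{u\in W_0}\mathbb E\,V(u)=s(\nu_1)-s(\nu_2).
\end{equation}

\begin{lemma}\label{lem:swap}
Suppose there are ergodic equilibrium states $\mu_1,\mu_2$ with slopes $s_1\ne s_2$. Then there is an ergodic equilibrium state $\nu'$ for pairs such that both marginals have slope $(s_1+s_2)/2$ and $V$ is not almost surely zero.
\end{lemma}

\begin{proof}
A typical ergodic component $\nu$ of $\mu_1\times\mu_2$ is an equilibrium state with marginals $\mu_1,\mu_2$. By \eqref{eq:meanV}, it has paths with $V\ne0$. On each such path, independently with probability $\frac12$, exchange $M_1$ and $M_2$. Let $\nu'$ be the law of the result.

The sum $M_1+M_2$ is unchanged. Inside $G_L$, each of the two pairs is determined by the other together with $O(L^{d-1})$ bits, one for each path segment that reaches $\partial G_L$. So the entropy is unchanged too, and $\nu'$ is an equilibrium state. An exchange reverses the velocity. By \eqref{eq:meanV}, the marginals of $\nu'$ therefore have equal slopes, and these slopes add up to $s_1+s_2$.

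To prove ergodicity, take a function of finitely many edges of the new pair, and average its translates over $[0,L)^d$. Given the old pair, two translates are independent unless some path with $V\ne0$ meets both supports. By \eqref{eq:velocity}, such a path has only $O(L)=o(L^d)$ vertices within distance $O(L)$ of a given point. By invariance and bounded convergence, the expected conditional variance of the average tends to zero. Its conditional mean is an ergodic average for $\nu$, and so tends to a constant.
\end{proof}

\begin{lemma}\label{lem:noballistic}
Let $\nu$ be an ergodic equilibrium state for pairs whose marginals have the same slope $s\in\mc N^\circ$. Then $V=0$ almost surely.
\end{lemma}

\begin{proof}
Suppose not. Then there is a linear functional $\ell$ such that $\ell(V)>0$ with positive probability. Put
\[
J(u)=\ell(\pi u-u)\,\one\{\ell(V(u))>0\},\qquad Q=[-1,1]^d.
\]
The mean of $J$ over a fundamental domain equals that of $\max(\ell(V),0)$. So by the ergodic theorem there is a $c_2>0$ such that almost surely
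\begin{equation}\label{eq:current}
\sum_{u\in LQ}J(u)=(c_2+o(1))L^d.
\end{equation}
We will remove this current by a finite modification of $M_2$, and show that it cannot be rerouted outside $LQ$.

An \emph{excursion} is a piece of orbit $u_0,\dots,u_k$ with $k\ge2$, where $u_0,u_k\in LQ$ and the other points lie outside $LQ$. Let $\Delta_L$ be the sum of $|u_k-u_1|$ over all excursions. We claim that $\mathbb E\Delta_L=o(L^d)$. Fix $K$. There are $O(L^{d-1})$ possible starting points, and each excursion contributes $O(\min(k,L))$. So excursions with $k\le K$ contribute $O(KL^{d-1})$. The same bound holds for those that start within $CK$ of two different faces of $LQ$. Any other excursion leaves the half-space containing $LQ$ that is bounded by the nearby face, and first returns to that half-space at a finite time greater than $K$. For a given starting point and half-space, these events decrease to the empty set as $K\to\infty$. Up to translation there are only finitely many such choices, as $L$ is an integer. This proves the claim. So along a subsequence, $\Delta_L=o(L^d)$ almost surely.

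By the ergodic theorem, the flows of $M_1$ and $M_2$ at scale $1/L$ both converge almost surely to the constant $s$. Fix a small $\delta$. Apply Theorem~\ref{thm:patching} with $R=(1-\delta)Q$, the single cube $(1-\delta)^2Q$, $\omega\equiv s$, $\tau=M_2$ and $\xi=M_1$, and round the result. For large $L$ we obtain a perfect matching $\tilde M_2$ of $\Lambda$ which agrees with $M_2$ outside $(1-\delta)LQ$ and with $M_1$ on $(1-\delta)^3LQ$. By (E3), the pair $(M_1,\tilde M_2)$ also satisfies \eqref{eq:velocity}. Define $\tilde\pi,\tilde V,\tilde J$ from it. Then $\tilde\pi=\pi$ outside $LQ$, and $\tilde J=0$ on $(1-\delta)^3LQ$.

If $u\notin LQ$ is not on an excursion, then its forward or its backward orbit avoids $LQ$. That half-orbit is the same for $\pi$ and $\tilde\pi$, so $\tilde V(u)=V(u)$ by \eqref{eq:velocity}. Now consider the flow which sends one unit from $u$ to $\pi u$ whenever $\ell(V(u))>0$, and its analog for $\tilde\pi$. Both are divergence-free, and they differ in finitely many places. Pairing their difference with the gradient of $\ell$ gives
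\[
\sum_u\big(J(u)-\tilde J(u)\big)=0.
\]
On the points $u_1,\dots,u_{k-1}$ of an excursion, $V$ and $\tilde V$ are constant. So these points contribute $0$ or $\pm\ell(u_k-u_1)$ to the sum. Therefore
\[
\sum_{u\in LQ}J(u)\le\sum_{u\in LQ}\tilde J(u)+C\Delta_L\le C\delta L^d+o(L^d).
\]
For small $\delta$ this contradicts \eqref{eq:current}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Suppose $\Sigma$ has more than one point. By ergodic decomposition, $\Sigma$ is the closed convex hull of the slopes of ergodic equilibrium states. By Lemma~\ref{lem:swap} these slopes are closed under taking midpoints, so they are dense in $\Sigma$. By Proposition~\ref{prop:interior} we can choose two of them, $s_1\ne s_2$, with $s_1\in\mc N^\circ$. Their midpoint lies in $\mc N^\circ$. The measure $\nu'$ of Lemma~\ref{lem:swap} then contradicts Lemma~\ref{lem:noballistic}.
\end{proof}

\section{Large deviations}\label{sec:ldp}

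\subsection{Set up, statement, and corollaries}

Fix a lattice $\Lambda$, a pair $(R,b)$, a lattice approximation $R_n$, and positive integers $N_n\to N\in\{1,2,\dots,\infty\}$. Let $\rho_n$ be the law of $\omega_M$, where the $N_n$-dimer cover $M$ of $R_n$ is sampled with probability proportional to $\wt(M)$ from one of the following sets.
\begin{itemize}
\item \emph{Hard boundary conditions:} all covers with prescribed multiplicities on $\partial R_n$. We assume that such covers exist, and that their common boundary value $T\omega_M$ tends to $b$.
\item \emph{Soft boundary conditions:} all covers with $\|T\omega_M-b\|\le\theta_n$, for given thresholds $\theta_n\to0$.
\end{itemize}
Put $\mc E_N(\omega)=\int_R\sigma_N(\omega(x))\,\dd x$. On $\AF(R)$ this is convex and continuous in $L^1$, hence weakly lower semicontinuous. So the function
\[
I(\omega)=\mc E_N(\omega)-\min_{\AF(R,b)}\mc E_N\quad\text{on }\AF(R,b),\qquad I=\infty\quad\text{elsewhere},
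\]
is a good rate function.

\begin{thm}[Large deviation principle]\label{thm:ldp}
There is a sequence $\theta_n^0\to0$, independent of $(N_n)$, with the following property. Suppose that either
\begin{enumerate}[(a)]
\item the boundary conditions are hard and $(R,b)$ is flexible, or
\item the boundary conditions are soft and $\theta_n\ge\theta_n^0$.
\end{enumerate}
Then for every Borel set $\mc B$ of flows,
\[
-\inf_{\mc B^\circ}I\le\liminf_{n\to\infty}\frac{\log\rho_n(\mc B)}{N_nn^d}\le\limsup_{n\to\infty}\frac{\log\rho_n(\mc B)}{N_nn^d}\le-\inf_{\overline{\mc B}}I.
\]
\end{thm}

\begin{rem}\label{rem:KW}
The statement for the iterated limit follows by choosing $N_n$ so large that it nearly attains the inner $\liminf$ or $\limsup$. Also, if $b$ extends to an asymptotic flow on a neighborhood of $R$, as assumed in \cite{KW}, then (b) needs only $|\partial R|=0$ in place of the Lipschitz condition. Indeed, the pullback in Lemma~\ref{lem:approx} is then unnecessary. Moreover (b) uses Theorem~\ref{thm:patching} only with $\omega_0=\omega$, where Lemma~\ref{lem:trace} is not needed.
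\end{rem}

\begin{cor}[Limit shape]\label{cor:shape}
If $(R,b)$ is flexible or $N=\infty$, then $\mc E_N$ has a unique minimizer $\omega_N$ on $\AF(R,b)$. In the setting of Theorem~\ref{thm:ldp}, for each neighborhood $\mc U$ of $\omega_N$ there is a $c>0$ such that $\rho_n(\mc U)\ge1-\ee^{-cN_nn^d}$ for large $n$.

For every $(R,b)$ and every finite $N$, any minimizer $\omega_N$ satisfies
\[
\int_R|\omega_N-\omega_\infty|^2\le C|R|\,\frac{1+\log N}N,
\]
where $C$ depends only on $\Lambda$.
\end{cor}

\begin{proof}
For $N=\infty$, uniqueness follows from strong convexity. Let $N$ be finite, and let $\omega^*$ witness flexibility. Suppose there are two distinct minimizers. Their midpoint $\omega$ is a minimizer too, and for almost every $x$, $\sigma_N$ is affine on the segment between their values at $x$. By Theorem~\ref{thm:C1}, $\sigma_N$ has no subgradient at $\omega(x)$ for $x$ in a set of positive measure. There its derivative toward the interior point $\omega^*(x)$ is $-\infty$ \cite[Theorem 23.3]{Ro}.

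We now perturb as in \cite[Section 7.2]{KW}. The quotients $t^{-1}\big(\sigma_N((1-t)\omega+t\omega^*)-\sigma_N(\omega)\big)$ are bounded above and decrease as $t\downarrow0$. By monotone convergence their integral tends to $-\infty$. This contradicts the minimality of $\omega$.

Concentration follows from the upper bound in Theorem~\ref{thm:ldp}. Finally, strong convexity and Corollary~\ref{cor:sigma} give
\[
c\int_R|\omega_N-\omega_\infty|^2\le\mc E_\infty(\omega_N)-\mc E_\infty(\omega_\infty)\le\mc E_N(\omega_\infty)-\mc E_\infty(\omega_\infty)\le\kappa_N|R|.\qedhere
\]
\end{proof}

For a set $\mc U$ of flows, let $Z_n(\mc U)$ be the weight of all $N_n$-dimer covers of $R_n$ with $\omega_M\in\mc U$. Let $Z_n^{\rm hard}(\mc U)$ be the weight of those which satisfy the hard boundary conditions. Write $\mc U_r(\omega)$ for the ball of radius $r$ about $\omega$. The theorem rests on two estimates.

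\begin{lemma}[Upper bound]\label{lem:upper}
For every $\omega\in\AF(R)$,
\[
\lim_{r\to0}\limsup_{n\to\infty}\frac{\log Z_n(\mc U_r(\omega))}{N_nn^d}\le-\mc E_N(\omega).
\]
\end{lemma}

\begin{lemma}[Lower bound]\label{lem:lower}
For every $\omega\in\AF(R)$ and $r>0$,
\[
\liminf_{n\to\infty}\frac{\log Z_n(\mc U_r(\omega))}{N_nn^d}\ge-\mc E_N(\omega).
\]
If $(R,b)$ is flexible and $T\omega=b$, the same holds for $Z_n^{\rm hard}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
By Lemma~\ref{lem:limits} and the continuity of $T$, each flow outside $\AF(R,b)$ has a neighborhood of $\rho_n$-measure zero for large $n$. The space of flows is compact. So it suffices to have the bounds of the two lemmas at each $\omega\in\AF(R,b)$, for the covers allowed by $\rho_n$. Applied to the whole space, they also determine the normalizing constant. This proves (a), and the upper bound for the weights in (b).

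For (b), choose a sequence $\omega^1,\omega^2,\dots$ which is $L^1$-dense in $\AF(R,b)$. For each $k$ there is an $n_k$ such that
\[
\frac{\log Z_n(\mc U_{1/k}(\omega^i))}{N_nn^d}\ge-\mc E_{N_n}(\omega^i)-\frac1k
\]
for all $n\ge n_k$, all $i\le k$ and all values of $N_n$. Otherwise we could extract a sequence of counterexamples along which $N_n$ converges in $\{1,\dots,\infty\}$, contradicting Lemma~\ref{lem:lower} and Corollary~\ref{cor:sigma}. Take $n_k$ increasing. For $n_k\le n<n_{k+1}$, let $\theta_n^0$ be the supremum of $\|T\omega'-b\|$ over these $k$ balls. Then $\theta_n^0\to0$ by the uniform continuity of $T$. All the covers just counted are allowed by $\rho_n$. So the lower bound holds at each $\omega^i$, and by the $L^1$ continuity of $\mc E_N$ it holds on all of $\AF(R,b)$.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Consider the cubes $Q\subset R^\circ$ of a grid of mesh $\delta$. Let $\bar\omega_Q$ be the mean of $\omega$ on $Q$, and choose any vectors $\alpha_Q\in\R^d$. If $\omega_M\in\mc U_r(\omega)$, then
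\[
\frac1{N_nn^d}\sum_{e\subset Q}M_e\vec e=|Q|\,\bar\omega_Q+o(1)
\]
as $n\to\infty$ and then $r\to0$. Restrict $M$ to the cubes, and apply \eqref{eq:cost} and Corollary~\ref{cor:cube} with the field $\alpha_Q$ in $Q$. The left side of the lemma is then at most
\[
\sum_Q|Q|\big(F_N(\alpha_Q)-\alpha_Q\cdot\bar\omega_Q\big)+C\Big|R\setminus\bigcup Q\Big|,
\]
with $C$ independent of the $\alpha_Q$. The infimum of the sum over the $\alpha_Q$ is $-\sum_Q|Q|\sigma_N(\bar\omega_Q)$. As $\delta\to0$ this tends to $-\mc E_N(\omega)$, by the Lebesgue differentiation theorem and the continuity of $\sigma_N$. The last term tends to zero.
\end{proof}

\subsection{Proof of the lower bound}

We first find enough covers of a cube with nearly constant flow. This is where differentiability enters.

\begin{lemma}\label{lem:family}
For every cube $Q$ and $s\in\mc N^\circ$, there are sets $\Xi_n$ of $N_n$-dimer covers of $Q$ whose flows tend uniformly to $s\one_Q$ and which satisfy
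\[
\wt(\Xi_n)\ge\exp\big(-N_nn^d(|Q|\sigma_N(s)+o(1))\big).
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be a subgradient of $\sigma_N$ at $s$. By Theorem~\ref{thm:C1}, the inequality $\alpha\cdot s'-\sigma_N(s')\le F_N(\alpha)$ is strict unless $s'=s$. So the upper semicontinuous functional $\int_Q(\alpha\cdot\omega-\sigma_N(\omega))$ on $\AF(Q)$ attains its maximum $|Q|F_N(\alpha)$ only at $\omega\equiv s$.

Use the edge weights $w_e\ee^{\alpha\cdot\vec e}$. By Lemma~\ref{lem:upper} for $R=Q$ and compactness, the covers with flow outside $\mc U_r(s\one_Q)$ have exponential growth rate strictly less than $|Q|F_N(\alpha)$. By Corollary~\ref{cor:cube}, those with flow inside have rate exactly $|Q|F_N(\alpha)$. With the original weights, their rate is therefore at least $|Q|(F_N(\alpha)-\alpha\cdot s)=-|Q|\sigma_N(s)$, up to an error that vanishes with $r$. Now let $r\to0$ slowly with $n$.
\end{proof}

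\begin{proof}[Proof of Lemma~\ref{lem:lower}]
In the hard case, let $\omega^*$ witness flexibility. In the other case, let $\omega^*\equiv s(p^0)$. Replacing $\omega$ by $(1-t)\omega+t\omega^*$ with $t$ small, we may assume that $\omega\in\mc N^\circ$ almost everywhere. In the hard case, let $N_n\tau_n$ be any allowed cover. In the other case, take $\tau_n$ from Lemma~\ref{lem:approx}. Either way, $T[\tau_n]\to T\omega$.

Fix a small $\delta$. Almost every $x$ is a Lebesgue point of both $\omega$ and $\sigma_N(\omega)$, and has $\omega(x)\in\mc N^\circ$. By Vitali's covering theorem, we can find finitely many disjoint cubes $Q_j\subset R^\circ$, centered at such points $x_j$, which cover all of $R$ except a volume $\delta$ and have the following property. With $s_j=\omega(x_j)$, condition \eqref{eq:good} holds, and the means of $|\omega-s_j|$ and $|\sigma_N(\omega)-\sigma_N(s_j)|$ on $Q_j$ are at most $\delta$.

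Let $\Xi_n^j$ be the sets given by Lemma~\ref{lem:family} for $Q_j$ and $s_j$. For large $n$, the conclusion of Theorem~\ref{thm:patching} holds for every choice of covers $N_n\xi_n^j\in\Xi_n^j$, since otherwise a sequence of bad choices would contradict that theorem. Multiply the resulting fractional cover by $N_n$ and round it. This gives an $N_n$-dimer cover $M$ of $R_n$ which agrees with the chosen covers at all white vertices of the $Q_j'$. In the hard case the vertex sums were already integers, so $M$ has the prescribed multiplicities.

Every limit point of the flows $\omega_M$ is an asymptotic flow equal to $s_j$ on $Q_j'$, and so lies within $O(\delta)$ of $\omega$ in $L^1$. Hence $\omega_M\in\mc U_r(\omega)$ if $\delta$ is small and $n$ is large. Only $O(\delta n^d)$ white vertices of $R_n$ lie outside the $Q_j'$. By \eqref{eq:cost}, the covers we have built have total weight at least
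\[
C^{-\delta N_nn^d}\prod_j\wt(\Xi_n^j)\ge\exp\big(-N_nn^d(\mc E_N(\omega)+O(\delta)+o(1))\big).
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\section{An example without flexibility}\label{sec:example}

We stack layers of disjoint lines whose directions alternate. Let $d=3$, $N=1$ and $w\equiv1$. There are two orbits of white vertices.
\begin{itemize}
\item White vertices in $\Z^3$ have edge vectors $(\pm\frac12,0,0)$ and $(0,\frac12,\frac12)$.
\item White vertices in $\Z^3+(0,0,\frac12)$ have edge vectors $(0,\pm\frac12,0)$ and $(\frac12,0,\frac12)$.
\end{itemize}
The black vertices are $\Z^3+(\frac12,0,0)$ and $\Z^3+(0,\frac12,\frac12)$. The graph is connected and $3$-regular, so it is a lattice.

All slopes have nonnegative third coordinate, and the bottom face of $\mc N$ is $[-\frac12,\frac12]^2\times\{0\}$. An invariant measure with slope in this face uses only horizontal edges. These form disjoint lines with two perfect matchings each, so the entropy is zero. By \eqref{eq:sigma1}, $\sigma_1$ vanishes on the whole face.

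Let $R=[0,1]^3$ and $b=0$. Testing $T\omega=0$ against $\varphi(x)=x_3$ shows that every $\omega\in\AF(R,0)$ takes values in the bottom face. So $I$ vanishes on $\AF(R,0)$. This set contains every small horizontal divergence-free field with compact support in $R^\circ$. Hence the minimizer is not unique.

Next, give the lines in each layer their two matchings alternately, and prescribe the multiplicities which this configuration induces on the cube. Its flows tend to $0$. The sum $\sum_eM_e\vec e$ is determined by the multiplicities, so every allowed cover uses only horizontal edges. These edges form a disjoint union of paths, so there is just one allowed cover. The lower bound of Theorem~\ref{thm:ldp} therefore fails for these hard boundary conditions at every nonzero $\omega\in\AF(R,0)$.

\section{Open questions}\label{sec:questions}

\begin{question}
The lattice of Section~\ref{sec:example} has $m=2$. If $m=1$ and $N$ is finite, is the minimizer unique for every $(R,b)$? For $\Z^3$ and $N=1$ this is asked in \cite{CSW}, where uniqueness is proved under a condition called semi-flexibility.
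\end{question}

\begin{question}
Corollary~\ref{cor:shape} provides limit shapes for the Aztec diamond and the Aztec cuboid for every finite $N$. Do they have facets, as conjectured in \cite{KW}? Our results do not decide this.
\end{question}

\begin{question}
By Theorem~\ref{thm:C1}, all equilibrium states for given weights have the same slope. Is the equilibrium state itself unique?
\end{question}

\end{document}
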